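\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Definition}[Lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{\mathrm{i}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\proof}{\noindent{\bf Proof.}\ }
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\Large\bf A rough path over multidimensional fractional Brownian motion with arbitrary Hurst index, optimal tails and smooth densities}
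\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\footnotesize
We construct an explicit rough path over $d$-dimensional fractional Brownian motion with any Hurst index $\alpha<1/2$. It is stationary and adapted, and its memory is as short as one wishes. Besides H\"older and rate of convergence estimates, it satisfies the Cass--Litterer--Lyons tail estimate with the optimal exponent $1+2\alpha$. The differential equations it drives have flows with moments of all orders and obey H\"ormander's theorem. These properties were known for $\alpha>1/4$ only.

The construction orders iterated integrals by scale and truncates the counterterms, so it leaves the finite Wiener chaoses. We show that this cannot be avoided: for $\alpha\le 1/4$, the tail estimate fails for every rough path whose L\'evy area lives in a finite sum of chaoses. This includes those given by Fourier normal ordering and by Volterra representations.
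\end{quote}

\tableofcontents

\section{Introduction}

Let $B=(B(1),\ldots,B(d))$ be a two-sided fractional Brownian motion (fBm) with Hurst index $\alpha\in(0,1)$. Its components are independent centered Gaussian processes with $B_0=0$ and $\E|B_t(i)-B_s(i)|^2=|t-s|^{2\alpha}$. We realize $B=B^0$, together with its analytic approximations $B^\eta$, by the harmonizable representation
\begin{equation}\label{eq:harm}
B^\eta_t=c_\alpha\int_\R e^{-\eta|\xi|}\,|\xi|^{\frac12-\alpha}\,\frac{e^{\II t\xi}-1}{\II\xi}\,W(d\xi),\qquad \eta\ge0,
\end{equation}
where $W$ is a complex white noise with the symmetry that makes $B^\eta$ real.

For $\alpha\le1/2$ the paths of $B$ are too irregular to give a classical meaning to
\begin{equation}\label{eq:rde}
dY_t=V_0(Y_t)\,dt+\sum_{i=1}^dV_i(Y_t)\,dB_t(i).
\end{equation}
Rough path theory \cite{Lyo,Gub,FV} solves (\ref{eq:rde}) once $B$ has been completed by tensors $\BB^n_{st}$, $n\le N:=\lfloor1/\alpha\rfloor$, which stand for its iterated integrals. They must have three properties:
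\begin{itemize}
\item[(i)] {\it H\"older continuity}: $\BB^n_{st}=O(|t-s|^{n\gamma})$ for every $\gamma<\alpha$;
\item[(ii)] {\it multiplicativity}: $\BB_{st}=\BB_{su}\BB_{ut}$ in the truncated tensor algebra;
\item[(iii)] {\it geometricity}: the shuffle relations hold.
\end{itemize}

If $\alpha>1/4$, the iterated integrals of the usual approximations of $B$ converge to a canonical rough path \cite{CQ}. If $\alpha\le1/4$ and $d\ge2$ they diverge. Rough paths over $B$ still exist by the extension theorem of Lyons and Victoir \cite{LV}, of which \cite{TZ,BZ} give constructive versions. The first explicit one is due to Unterberger \cite{Unt10}. His main theorem provides rough paths over the $B^\eta$, living in the Wiener chaoses of $B$, whose $n$-th level has size $|t-s|^{n\alpha}$ in $L^2$ and converges at the rate $\eta^\alpha$. Other constructions in the chaoses followed \cite{NT,Unt13}.

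More recently, Chevyrev and Ferrucci \cite{ChF} proved that for $\alpha\le1/4$ no square-integrable rough path over $B$ is local, that is, determined on each interval by the increments of $B$ on that interval. Han \cite{Han} removed the moment assumption. In the positive direction, Xu \cite{Xu} obtained for every $\alpha\le1/4$ a rough path in the chaoses which is stationary, self-similar and adapted to the whole past of $B$, with sharp moment bounds.

These results allow one to solve (\ref{eq:rde}) path by path, but they say little about the law of the solution. A H\"older estimate only bounds the Jacobian of the flow by $\exp(C\|\BB\|^{1/\gamma})$, which is not integrable. Cass, Litterer and Lyons \cite{CLL} replaced the H\"older norm by the number $\cN$ of intervals of unit variation needed to cover $[0,T]$ (Definition \ref{def:N} below). For the canonical rough path with $1/4<\alpha<1/2$, one has $\P(\cN>n)\le Ce^{-cn^{1+2\alpha}}$; see \cite{CLL}, and \cite{FGGR} for the exact exponent. This gives all moments of the Jacobian, and it is a key input in the proof of H\"ormander's theorem for $\alpha>1/4$ by Cass, Hairer, Litterer and Tindel \cite{CHLT}, which followed \cite{BH,CF}. Both proofs integrate $B$ against Cameron--Martin paths in the sense of Young, and this stops at $\alpha=1/4$. To our knowledge, neither result was available for any rough path over $B$ with $\alpha\le1/4$ and $d\ge2$.

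\bigskip

We first describe our construction for the L\'evy area. Let $x^y(t)$ be an average of a path $x$ over a window of length of order $y$ to the left of $t$. Write $x^y_{st}=x^y(t)-x^y(s)$ and $\cA^y_{st}=\int_s^tx^y_{st'}\otimes dx^y(t')$. An integration by parts gives
\[
\partial_y\cA^y_{st}=x^y_{st}\otimes\partial_yx^y(t)-\partial_yx^y(s)\otimes x^y_{st}-\int_s^t[\partial_tx^y,\partial_yx^y](t')\,dt'.
\]
The two boundary terms are integrable at $y=0$ whenever $x$ is H\"older continuous. The last term is an increment, so it may be removed by a counterterm without harming multiplicativity. This is the increment/boundary decomposition of \cite{Unt10}, with a scale in place of a Fourier mode.

The counterterm is quadratic in $x$, and this is a problem. A slow oscillation of $B$ with amplitude $R$ has probability about $e^{-R^2}$. Through the counterterm it creates a drift of size $R^2$, so that $\cN$ has at best an exponential tail. We therefore truncate the counterterm wherever the oscillation of $x$ exceeds $1$. This changes nothing at small scales, where the divergence lies.

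\bigskip

Our main result is the following.

\begin{Theorem}\label{th:main}
Let $\alpha\in(0,1/2)$, $d\ge1$, $\ell>0$ and $\gamma\in(\frac1{N+1},\alpha)$. There is an explicit, locally Lipschitz map $\cR$, independent of $\gamma$, which sends each locally $\gamma$-H\"older path $x:\R\to\R^d$ to a $\gamma$-H\"older rough path over $x$. It commutes with time shifts and with orthogonal maps of $\R^d$, and $(\cR x)_{st}$ depends only on the increments of $x$ on $[s-\ell,t]$. The rough paths $\BB^\eta=\cR B^\eta$, $\eta\ge0$, have the following properties, with constants independent of $\eta,\eta_1,\eta_2$.
\begin{itemize}
\item {\rm(H\"older estimate and rate of convergence)} For $q<\infty$, $n\le N$ and $0<t-s\le1$,
\begin{align*}
\|\BB^{n,\eta}_{st}\|_{L^q}&\le C|t-s|^{n\alpha},\\
\|\BB^{n,\eta_1}_{st}-\BB^{n,\eta_2}_{st}\|_{L^q}&\le C|t-s|^{(n-1)\alpha}\min(|\eta_1-\eta_2|,|t-s|)^{\alpha}.
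\end{align*}
If $n\alpha=1$, both bounds carry an extra factor $1+|\log(t-s)|$.
\item {\rm(tail estimate)} For every $T>0$ and $n\ge1$,
\[
\P\big(\cN_{[0,T]}(\BB^\eta)>n\big)\le C\exp(-c\,n^{1+2\alpha}).
\]
\item {\rm(H\"ormander's theorem)} Let $V_0,\ldots,V_d$ be vector fields on $\R^m$, bounded with all their derivatives, and let $Y_0\in\R^m$. Assume that $V_1,\ldots,V_d$ and the iterated Lie brackets of $V_0,\ldots,V_d$ of length at least two span $\R^m$ at the point $Y_0$. Then for every $T>0$, the solution $Y_T$ of (\ref{eq:rde}) driven by $\BB^0$ has a smooth density, bounded with all its derivatives.
\end{itemize}
\end{Theorem}

By Proposition \ref{prop:flow}, the tail estimate implies that all derivatives of the flow of (\ref{eq:rde}) have moments of all orders. This fact and H\"ormander's theorem are thus available for every $\alpha\in(0,1)$. The next result shows that the exponent $1+2\alpha$ cannot be improved, and that one has to leave the chaoses to reach it.

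\begin{Theorem}\label{th:opt}
Let $\alpha\in(0,1/2)$ and $\gamma\in(\frac1{N+1},\alpha)$. Let $X$ be any $\gamma$-H\"older rough path over $B$ on $[0,1]$ which is a measurable function of $B$.
\begin{enumerate}
\item One has $\P(\cN_{[0,1]}(X)>n)\ge c\exp(-Cn^{1+2\alpha})$ for all $n\ge1$.
\item Assume that $\alpha\le1/4$, that $d\ge2$, and that the component $X^2_{01}(1,2)$ belongs to a finite sum of Wiener chaoses of $B$. Then $\P(\cN_{[0,1]}(X)>n)\ge c\,e^{-Cn}$ for all $n\ge1$.
\end{enumerate}
\end{Theorem}

The second statement applies to the rough paths of \cite{Unt10,NT,Unt13,Xu}. In exchange for the new properties, our rough path is not self-similar, and its moment bounds are local in time and lose a logarithm when $n\alpha=1$. We return to this in subsection \ref{ss:remarks}.

\bigskip

The article is organized as follows. Section \ref{s:prelim} collects the results on rough paths and Gaussian measures that we use. Section \ref{s:lift} constructs $\cR$ for an arbitrary H\"older path. Section \ref{s:fbm} proves the moment and tail estimates for fBm, and Section \ref{s:horm} proves H\"ormander's theorem. Section \ref{s:end} contains the proof of Theorem \ref{th:opt} and some remarks.

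\bigskip

{\bf Notations.} We write $a\lesssim b$ for $a\le Cb$, and $\|\cdot\|_q$ for the norm of $L^q(\P)$. A quantity is $O(\eps^\infty)$ if it is $O(\eps^j)$ for every $j$. Paths are considered up to additive constants. Iterated integrals are written with the earliest time first, which is the reverse of the order used in \cite{Unt10}.

\section{Rough paths, flows and Gaussian tools}\label{s:prelim}

From now on $\alpha<1/2$ and $\frac1{N+1}<\gamma<\alpha$, so that $N\gamma<1<(N+1)\gamma$. Let $\mathfrak g^N$ be the Lie algebra generated by the basis $e_1,\ldots,e_d$ of $\R^d$ in the tensor algebra truncated at level $N$. The group $G^N=\exp\mathfrak g^N$ consists of the tensors which satisfy the shuffle relations.

\begin{Definition}[rough paths]
A $\gamma$-H\"older rough path over $x$ on an interval $I$ is a family $X_{st}\in G^N$, $s\le t$ in $I$, such that $X_{st}=X_{su}X_{ut}$, $X^1_{st}=x(t)-x(s)$ and $\|X\|<\infty$. Here
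\[
\|X\|=\max_{n\le N}\sup_{s<t}\frac{|X^n_{st}|^{1/n}}{|t-s|^\gamma},\qquad
\rho_I(X,X')=\max_{n\le N}\sup_{s<t}\frac{|X^n_{st}-X'^n_{st}|}{|t-s|^{n\gamma}}.
\]
\end{Definition}

\begin{Definition}[counting number]\label{def:N}
Let $\omega_X(s,t)=\sum_{n\le N}\sup\sum_i|X^n_{t_it_{i+1}}|^{1/(n\gamma)}$, the supremum being over the partitions of $[s,t]$. Then $\cN_I(X)$ is the least number of intervals in a partition of $I$ with $\omega_X\le1$ on each interval.
\end{Definition}

To treat the drift we add a letter $0$, with generator $e_0$. For a word $w$ in $\{0,\ldots,d\}$, let $n_0(w)$ be its number of zeros and $n(w)$ its number of other letters. For each $M\ge N$, the pair $(t-s,X_{st})$ has a unique multiplicative extension $Z_{st}$ to the step-$M$ group over $\R^{d+1}$ such that
\begin{equation}\label{eq:ext}
|Z^w_{st}|\lesssim\|X\|^{n(w)}|t-s|^{\gamma n(w)+n_0(w)}.
\end{equation}
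This is Lyons' extension theorem combined with Young pairing \cite[Chapter 9]{FV}; every new word has an exponent larger than $1$, so the sewing lemma applies. We call $Z$ the {\it signature} of $X$. It is continuous in $X$ under uniform convergence with bounded $\|X\|$. If $\partial_tX_{st}=X_{st}A(t)$ with $A$ continuous and $\mathfrak g^N$-valued, then $\partial_tZ_{st}=Z_{st}(e_0+A(t))$ by uniqueness.

Let $V_0,\ldots,V_d$ be as in Theorem \ref{th:main}, and let $\Phi_{st}[X]$ be the flow of diffeomorphisms of (\ref{eq:rde}) driven by $X$. For a tensor $Z$ of order at most $M$, put
\[
\cP(Z)=\sum_{|w|\le M}Z^w\,(V_{w_1}\cdots V_{w_{|w|}}\mathrm{id})(Y_0).
\]
If $\beta$ is a bracket of the $e_i$ and $V_\beta$ is the same bracket of the $V_i$, then $\cP(\beta)=V_\beta(Y_0)$.

\begin{Proposition}\label{prop:flow}
For $I=[s,t]\subset[0,T]$ and $j\ge1$,
\begin{align}
\|D^j\Phi_{st}[X]\|_\infty+\|(D\Phi_{st}[X])^{-1}\|_\infty&\le e^{C_j\cN_I(X)},\label{eq:jac}\\
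\|\Phi_{st}[X]-\Phi_{st}[X']\|_\infty&\le e^{C(\cN_I(X)+\cN_I(X'))}\rho_I(X,X'),\label{eq:lip}\\
|\Phi_{st}[X](Y_0)-\cP(Z_{st})|&\le C_M\big((1+\|X\|)|t-s|^\gamma\big)^{M+1}.\label{eq:euler}
\end{align}
\end{Proposition}

The bound (\ref{eq:euler}) is the Euler estimate \cite[Corollary 10.15]{FV}. When the counting numbers equal $1$, (\ref{eq:jac}) and (\ref{eq:lip}) are the standard local estimates of \cite[Chapters 10 and 11]{FV}. The general case follows by composing flows along a partition, as in \cite{CLL,BFRS}.

The Cameron--Martin space $\cH$ of $B$ has norm $\|h\|_\cH^2=c\int|\xi|^{1+2\alpha}|\hat h(\xi)|^2d\xi$. We use two classical facts \cite{Bog}. First, if $F$ is measurable, a.s.\ finite, and $|F(x+h)-F(x)|\le C\|h\|_\cH$ for all $h\in\cH$, then $F(B)$ exceeds its median by $\lambda$ with probability at most $e^{-\lambda^2/2C^2}$. Second, the Cameron--Martin formula gives, for $h\in\cH$, any event $U$ and any symmetric event $U'$,
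\begin{equation}\label{eq:CM}
\P(B\in U)\ge e^{-\|h\|_\cH^2}\,\P(B+h\in U)^2,\qquad \P(B-h\in U')\ge e^{-\|h\|_\cH^2/2}\,\P(B\in U').
\end{equation}

\section{Scale ordering with truncated counterterms}\label{s:lift}

Apart from the truncation, the construction below is a relative of those in \cite{NT,Xu}, which use signatures in an auxiliary variable. Paths with a Lie-valued velocity, and the bracket drifts they produce, are studied in \cite{FO,BFPP}.

\subsection{From scales to counterterms}

Fix a smooth function $\varphi$ with compact support in $(0,\ell)$ and integral $1$. For a continuous path $x$ and $y>0$, put
\[
x^y(t)=\int\varphi(b)\,x(t-yb)\,db,\qquad f[x]=(u,v)=(y\,\partial_tx^y,\ y\,\partial_yx^y),
\]
and $|f|=\max(|u|,|v|)$. The fields $u,v$ and their derivatives $y^{i+j}\partial_t^i\partial_y^j$ all have the form
\begin{equation}\label{eq:psi}
\int\psi(b)\,x(t-yb)\,db,\qquad\psi\in C_c^\infty((0,\ell)),\quad\int\psi=0.
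\end{equation}
Hence the seminorm $[x]_I=\sup\{y^{-\gamma}|f[x](t,y)|:\ t\in I,\ 0<y\le1\}$ is bounded by a multiple of the $\gamma$-H\"older seminorm of $x$ on $I+[-\ell,0]$.

We build the counterterms from a second field $\bar f$. It will be a truncation of $f$, but Section \ref{s:horm} needs other choices too.

\begin{Definition}[regularized iterated integrals]\label{def:reg}
Let $x$ be a continuous path, $(u,v)=f[x]$, and let $\bar f=(\bar u,\bar v)$ be a continuous field on $I\times(0,1]$. Put $a_1=\bar u$ and
\begin{equation}\label{eq:an}
a_n(t,y)=-y\int_y^1[a_{n-1},\bar v](t,z)\,\frac{dz}{z^2}\quad(2\le n\le N),\qquad A=\frac{u+a_2+\cdots+a_N}{y}.
\end{equation}
For $0<y\le1$, let $X^y_{st}\in G^N$ solve $\partial_tX^y_{st}=X^y_{st}A(t,y)$ with $X^y_{ss}=1$.
\end{Definition}

Each $X^y$ is multiplicative and lies over $x^y$. We write $X^{n,y}$ for its $n$-th level.

\begin{Lemma}[increment/boundary decomposition]\label{lem:dec}
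One has
\begin{equation}\label{eq:dy}
\partial_yX^y_{st}=\frac{X^y_{st}\,v(t,y)-v(s,y)\,X^y_{st}}{y}+\int_s^tX^y_{st'}\,Q(t',y)\,X^y_{t't}\,dt',
\end{equation}
where $Q=Q_2+\cdots+Q_N$, with $y^2Q_2=[\bar u,\bar v]-[u,v]$ and $y^2Q_n=[a_{n-1},\bar v-v]$ for $n\ge3$.
\end{Lemma}

\proof By variation of constants, $\partial_yX^y_{st}=\int_s^tX^y_{st'}\,\partial_yA\,X^y_{t't}\,dt'$. Moreover
\[
\partial_{t'}\big(X^y_{st'}\,(v/y)\,X^y_{t't}\big)=X^y_{st'}\big(\partial_t(v/y)+[A,v/y]\big)X^y_{t't}.
\]
So (\ref{eq:dy}) holds with $Q=\partial_yA-\partial_t(v/y)-[A,v/y]$. The first level of $Q$ is $\partial_y\partial_tx^y-\partial_t\partial_yx^y=0$. The other levels follow from $\partial_y(a_n/y)=[a_{n-1},\bar v]/y^2$. \eop

\subsection{Estimates for regularized iterated integrals}

The next lemma allows random data, so that it gives pathwise bounds and moment bounds at once.

\begin{Lemma}\label{lem:est}
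Let $\theta\in(0,1/N]$. Let $e\ge0$ be a non-increasing function on $(0,1]$, and put $\cE(r)=\int_0^ry^{\theta-1}e(y)\,dy$. Consider two pairs $(x,\bar f)$, $(x',\bar f')$, possibly random, with $f=f[x]$ and $f'=f[x']$. Assume that for each $q<\infty$ there is $K_q$ such that, on $I\times(0,1]$, both pairs satisfy
\begin{equation}\label{eq:H1}
\|f\|_q+\|\bar f\|_q\le K_qy^\theta,\qquad\|f-\bar f\|_q\le K_qy,
\end{equation}
and that
\begin{equation}\label{eq:H2}
\|f-f'\|_q+\|\bar f-\bar f'\|_q\le K_qy^\theta e(y),\qquad\|(f-\bar f)-(f'-\bar f')\|_q\le K_qy\,e(y).
\end{equation}
Then $X^y_{st}$ has a limit $X_{st}=X^0_{st}$ in $L^q$ as $y\to0$. For $t-s\le r\le1$ and $0\le y\le r$,
\begin{equation}\label{eq:est}
\|X^{n,y}_{st}\|_q\lesssim r^{n\theta},\qquad\|X^{n,y}_{st}-X'^{n,y}_{st}\|_q\lesssim r^{(n-1)\theta}\cE(r),
\end{equation}
with an extra factor $1+|\log r|$ if $n\theta=1$.

If the data are deterministic, with $K_q=K$ and $\theta=\gamma$, then $X$ is a $\gamma$-H\"older rough path over $x$, and $X^y\to X$ uniformly with bounded $\|X^y\|$. The constants are then $O((1+K)^{C_0})$, with $C_0$ depending only on $N$.
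\end{Lemma}

\proof Products are estimated by H\"older's inequality, and $q$ may change from line to line.

\underline{First step.} If $n\theta<1$, then $y\int_y^1z^{n\theta-2}dz\lesssim y^{n\theta}$. Since $e$ is non-increasing, induction on $n$ gives
\begin{equation}\label{eq:abound}
\|a_n\|_q\lesssim y^{n\theta},\qquad\|a_n-a_n'\|_q\lesssim y^{n\theta}e(y).
\end{equation}
If $n\theta=1$, then $n=N$ and a factor $1+|\log y|$ appears. The field $Q$ does not involve $a_N$, and each of its terms contains a component of $f-\bar f$. Therefore
\begin{equation}\label{eq:Qbound}
\|Q_n\|_q\lesssim y^{(n-1)\theta-1},\qquad\|Q_n-Q_n'\|_q\lesssim y^{(n-1)\theta-1}e(y).
\end{equation}

\underline{Second step.} Let $t-s\le y$. The tensor $X^{n,y}_{st}$ is a finite sum of iterated integrals over $[s,t]$ of levels of $A$ whose degrees add up to $n$. Hence
\begin{equation}\label{eq:horiz}
\|X^{n,y}_{st}\|_q\lesssim\frac{t-s}{y}\,y^{n\theta},\qquad\|X^{n,y}_{st}-X'^{n,y}_{st}\|_q\lesssim y^{n\theta}e(y),
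\end{equation}
with the same logarithm if $n\theta=1$. Since $r^\theta e(r)\le\cE(r)$, this proves (\ref{eq:est}) for $y=r$.

\underline{Third step.} We prove (\ref{eq:est}) for $y<r$ by induction on $n$. At level $n$, the right side of (\ref{eq:dy}) involves only lower levels of $X^y$. The boundary terms are $O(r^{(n-1)\theta}y^{\theta-1})$. The term containing $Q_j$, $2\le j\le n$, is $O(r^{1+(n-j)\theta}y^{(j-1)\theta-1})$, which is smaller because $y\le r\le1$. Differences are treated in the same way, one factor at a time. Thus
\begin{align*}
\|\partial_yX^{n,y}_{st}\|_q&\lesssim r^{(n-1)\theta}y^{\theta-1},\\
\|\partial_y(X^{n,y}_{st}-X'^{n,y}_{st})\|_q&\lesssim y^{\theta-1}\big(r^{(n-1)\theta}e(y)+r^{(n-2)\theta}\cE(r)\big).
\end{align*}
Integrating between $y$ and $r$ gives (\ref{eq:est}). The first bound is integrable at $0$, which gives convergence as $y\to0$, uniformly for $t-s\le1$. Longer intervals are reached by multiplicativity.

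In the deterministic case with $\theta=\gamma$, the bounds (\ref{eq:est}) and (\ref{eq:horiz}) show that $\|X^y\|$ is bounded. Multiplicativity and membership in $G^N$ pass to the limit. Each estimate multiplies a number of factors that depends only on $N$, which gives the last assertion. \eop

\subsection{Choice of the truncation}

Let $\tau(z)=z/\max(1,|z|)$ for $z\in\R^d$, and write $\tau f=(\tau(u),\tau(v))$.

\begin{Definition}[the map $\cR$]
For a locally $\gamma$-H\"older path $x$, let $\cR x$ be the limit of $X^y$ as $y\to0$ for the choice $\bar f=\tau f[x]$.
\end{Definition}

The map $\tau$ is $1$-Lipschitz and is the identity on the unit ball. So for $\theta\in(0,1)$,
\begin{equation}\label{eq:tau}
|f-\tau f|\le|f|^{1/\theta},\qquad|(f-\tau f)-(f'-\tau f')|\le2|f-f'|\,(|f|+|f'|)^{1/\theta-1}.
\end{equation}
Lemma \ref{lem:est} therefore applies with $\theta=\gamma$ and $e=[x-x']_I$. It shows that $\cR x$ is a rough path over $x$, and that on a compact interval $I$,
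\begin{equation}\label{eq:Rlip}
\rho_I(\cR x,\cR x')\lesssim(1+[x]_I+[x']_I)^{C}\,[x-x']_I.
\end{equation}
The construction commutes with time shifts and orthogonal maps. The tensor $(\cR x)_{st}$ depends only on $f[x]$ on $[s,t]\times(0,1]$, hence only on the increments of $x$ on $[s-\ell,t]$. This proves the deterministic part of Theorem \ref{th:main}.

The purpose of the truncation is the following bound, which assumes nothing about $x$ at large scales.

\begin{Lemma}[good intervals]\label{lem:good}
For an interval $J$ of length $|J|\le1$, put
\[
o_J(x)=\sup\big\{(|J|/y)^\gamma\,|f[x](t,y)|:\ t\in J,\ 0<y\le|J|\big\}.
\]
If $o_J(x)\le1$, then $\cN_J(\cR x)\le C$, where $C$ depends only on $N$ and $\gamma$.
\end{Lemma}

\proof Let $r=|J|$. Since $|\bar f|\le1$, formula (\ref{eq:an}) gives $|a_n|\le2^{n-1}$ everywhere. On $J\times(0,r]$ we have $\bar f=f$, hence $Q=0$, and
\[
a_n(t,y)=\frac yr\,a_n(t,r)-y\int_y^r[a_{n-1},v](t,z)\,\frac{dz}{z^2}.
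\]
By induction, $|a_n|\lesssim(y/r)^{n\gamma}$ there. After dividing $t$ and $y$ by $r$, the bounds on $u$, $v$, $a_n$ and $Q$ used in the second and third steps of Lemma \ref{lem:est} thus hold with constants depending only on $N$ and $\gamma$. Those steps give $|(\cR x)^n_{st}|\lesssim((t-s)/r)^{n\gamma}$ on $J$. Hence $\omega_{\cR x}(s,t)\lesssim(t-s)/r$, and it suffices to cut $J$ into a bounded number of equal parts. \eop

\section{Rough path construction for fBm: moment and tail estimates}\label{s:fbm}

\subsection{H\"older estimate and rate of convergence}

Let $\delta=|\eta_1-\eta_2|$. By (\ref{eq:harm}), the variance of (\ref{eq:psi}) for $x=B^{\eta_1}-B^{\eta_2}$ is a constant times
\[
\int|\hat\psi(y\xi)|^2\,\big|e^{-\eta_1|\xi|}-e^{-\eta_2|\xi|}\big|^2\,|\xi|^{-1-2\alpha}\,d\xi\lesssim y^{2\alpha}\min(1,\delta/y)^2.
\]
Here we used that $\hat\psi$ is a Schwartz function vanishing at $0$. In the same way $\|f[B^\eta]\|_2\lesssim y^\alpha$. These variables are Gaussian, so the bounds hold in every $L^q$. By (\ref{eq:tau}), the hypotheses of Lemma \ref{lem:est} hold with $\theta=\alpha$ and $e(y)=\min(1,\delta/y)$. Then $\cE(r)\lesssim\min(\delta,r)^\alpha$, and (\ref{eq:est}) with $r=t-s$ and $y=0$ gives the two moment estimates of Theorem \ref{th:main}.

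\subsection{Tail estimate}

As in \cite{CLL}, the tail estimate comes from Gaussian isoperimetry. We apply it to a functional of the path alone. We may assume that $T$ is an integer. Let $J$ range over the dyadic subintervals of $[0,T]$ of length at most $1$, and put
\[
F(x)=\Big(\sum_J|J|^{-2\alpha}\,\big(o_J(x)-\tfrac12\big)_+^2\Big)^{1/2}.
\]
Since $o_J(x)\le[x]_{[0,T]}|J|^\gamma$, the sum is finite, and $F$ is bounded on sets where $[x]_{[0,T]}$ is bounded.

\begin{Lemma}\label{lem:F}
For every locally $\gamma$-H\"older path $x$ and every $h\in\cH$,
\[
\cN_{[0,T]}(\cR x)\lesssim1+F(x)^{2/(1+2\alpha)},\qquad|F(x+h)-F(x)|\lesssim\|h\|_\cH.
\]
\end{Lemma}

\proof Call $J$ bad if $o_J(x)>1$, and let $n$ be the number of bad intervals. Start from the unit intervals and bisect every bad interval that appears. This ends with a partition of $[0,T]$ into at most $T+n$ intervals, none of them bad. By Lemma \ref{lem:good}, $\cN_{[0,T]}(\cR x)\lesssim T+n$.

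If $n\ge1$, fewer than $n/2$ of our dyadic intervals are longer than $4T/n$. So at least $n/2$ bad intervals have length at most $4T/n$, and $F(x)^2\ge\frac n8(n/4T)^{2\alpha}$. This proves the first bound.

Each $o_J$ is a seminorm, so $|F(x+h)-F(x)|^2\le\sum_J|J|^{-2\alpha}o_J(h)^2$. Let $m_J$ be the supremum of $|f[h]|$ over the box $J\times[|J|/2,|J|]$. Then $o_J(h)^2\lesssim\sum_{J'\subset J}(|J|/|J'|)^{2\gamma}m_{J'}^2$. Since $\gamma<\alpha$, summing first over $J\supset J'$ gives
\[
\sum_J|J|^{-2\alpha}o_J(h)^2\lesssim\sum_J|J|^{-2\alpha}m_J^2.
\]
By the Sobolev embedding on a rescaled box, $m_J^2$ is bounded by a constant times the integral over that box of $\sum_{i+j\le2}|y^{i+j}\partial_t^i\partial_y^jf[h]|^2$ against $dt\,dy/y^2$. By (\ref{eq:psi}) and Plancherel's formula, the last sum over $J$ is then bounded by finitely many terms of the form
\[
\int_\R|\hat h(\xi)|^2\int_0^\infty|\hat\psi(y\xi)|^2\,y^{-2-2\alpha}\,dy\,d\xi=C\|h\|_\cH^2.
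\]
The inner integral converges at $0$ because $\hat\psi(0)=0$ and $\alpha<1/2$. \eop

By Kolmogorov's criterion, $[B^\eta]_{[0,T]}$ has moments of all orders, uniformly in $\eta$. So the medians of $F(B^\eta)$ are bounded. The multiplier $e^{-\eta|\xi|}$ is a contraction of $\cH$. Gaussian concentration therefore gives $\P(F(B^\eta)>\lambda)\le Ce^{-c\lambda^2}$, uniformly in $\eta$. With the first bound of Lemma \ref{lem:F}, this proves the tail estimate of Theorem \ref{th:main}.

\section{Smoothness of densities}\label{s:horm}

The usual proof of H\"ormander's theorem does not apply here. A perturbation of $B$ also changes the counterterms, so the Malliavin derivative of $Y_T$ is not given by the usual formula. Instead, we perturb $B$ in finitely many smooth directions living at a small scale near $t=0$. The signature over a short initial interval is then, up to a negligible error, a polynomial in these directions. Its leading part does not depend on the rest of the noise, and we show that it is non-degenerate.

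The reduction to a truncated signature goes back to Kusuoka and Stroock \cite{KS}. The choice of the time scale as a power of the Fourier variable is as in \cite{FP}.

\subsection{A sublevel set estimate}

The following lemma is proved by Weyl differencing, in the spirit of \cite{Bir}. What matters for us is that it is uniform in the lower order terms.

\begin{Lemma}\label{lem:weyl}
For all integers $\nu\ge0$ and $p\ge1$ there exist $K\ge1$, $\delta>0$ and $C$ with the following property. Let $P_1,\ldots,P_K$ be real polynomials on $\R^K$ of degree at most $\nu$. Assume that the coefficients of the degree $\nu$ part of $P_j$ differ from those of $x_j^\nu$ by less than $\delta$. Then for every $\rho>0$, the set $U=\{x\in[0,1]^K:\ \max_j|P_j(x)|\le\rho\}$ has Lebesgue measure $|U|\le C\rho^p$.
\end{Lemma}

\proof We use induction on $\nu$. If $\nu=0$, take $K=1$ and $\delta=1/2$; then $U$ is empty for $\rho\le1/2$.

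Let $\nu\ge1$, and let $K',\delta'$ correspond to the pair $(\nu-1,2p+1)$. Take $K=2pK'$ and split the coordinates into $2p$ blocks of size $K'$. For $\lambda\in\R^{2p}$, let $\tilde\lambda\in\R^K$ be equal to $\lambda_b$ on the $b$-th block. The function $x\mapsto\int_{[0,1]^{2p}}\mathbf 1_U(x+\tilde\lambda)\,d\lambda$ has integral $|U|$ and is supported in $[-1,1]^K$. By the Cauchy--Schwarz inequality,
\[
|U|^2\le2^K\int_{[-1,1]^{2p}}|U\cap(U-\tilde\lambda)|\,d\lambda.
\]
Fix $\lambda\neq0$ and a block $b$ with $|\lambda_b|=|\lambda|_\infty$. For $j$ in this block, consider
\[
\frac{P_j(x+\tilde\lambda)-P_j(x)}{\nu\lambda_b}.
\]
This polynomial has degree at most $\nu-1$, and its part of degree $\nu-1$ is $x_j^{\nu-1}+O(\delta)$. On $U\cap(U-\tilde\lambda)$ it is bounded by $2\rho/|\lambda|_\infty$. Freeze the variables outside the block. If $\delta$ is small enough, the induction hypothesis and Fubini's theorem give
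\[
|U\cap(U-\tilde\lambda)|\lesssim\min\big(1,(\rho/|\lambda|_\infty)^{2p+1}\big).
\]
The integral of the right side over $\R^{2p}$ is $O(\rho^{2p})$. \eop

\subsection{Non-degeneracy along smooth directions}\label{ss:smooth}

This subsection is deterministic. Fix $M\ge N$. In the free step-$M$ nilpotent Lie algebra on $e_0,\ldots,e_d$, let $\fn$ be the ideal generated by $e_1,\ldots,e_d$. The whole algebra is $\R e_0\oplus\fn$. Choose a basis of $\fn$ made of brackets $\beta$, and let $D=\dim\fn$. Each $\beta$ has well-defined numbers of letters $n_0(\beta)$ and $n(\beta)\ge1$. Let $\Lambda_{a,b}$ be the automorphism which multiplies $e_0$ by $a$ and $e_1,\ldots,e_d$ by $b$.

Let $\cS$ be the space of functions $h:\R\to\R^d$ whose Fourier transform is smooth with compact support in $\R\setminus\{0\}$. For $h\in\cS$ and every $j$,
\begin{equation}\label{eq:decay}
|\partial_th^y(t)|+|\partial_yh^y(t)|\lesssim(1+|t|+y)^{-j}.
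\end{equation}
Take $\bar f=f[h]$ in (\ref{eq:an}), replace the upper limit $1$ by $\infty$, and let $y\to0$. This gives the velocity
\begin{equation}\label{eq:Ah}
A[h]=\partial_th+\sum_{n=2}^N(-1)^{n-1}\int_{z_2>\cdots>z_n>0}\big[\cdots\big[[\partial_th^{z_2},\partial_yh^{z_2}],\partial_yh^{z_3}\big],\ldots,\partial_yh^{z_n}\big]\,dz,
\end{equation}
which decreases rapidly in $t$. Let $Z_t[h]$ solve $\partial_tZ_t=Z_t(e_0+A[h](t))$ with $Z_0=1$. Writing $\partial_k$ for the derivative with respect to $h$ in the direction $k\in\cS$, we set
\begin{equation}\label{eq:Omega}
\Omega_h(k)=\lim_{t\to\infty}(\partial_kZ_t)Z_t^{-1}=\int_0^\infty Z_t[h]\ \partial_kA[h](t)\ Z_t[h]^{-1}\,dt\ \in\fn.
\end{equation}
This is linear in $k$. Its component along $\beta$ is a homogeneous polynomial of degree $n(\beta)-1$ in $h$.

Put $\theta=1/(2N)$, $\Theta_\lambda h(t)=\lambda^\theta h(t/\lambda)$ and $\Lambda_\lambda=\Lambda_{\lambda,\lambda^\theta}$. A change of variables gives
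\begin{equation}\label{eq:cov}
\Omega_{\Theta_\lambda h}(\Theta_\lambda k)=\Lambda_\lambda\Omega_h(k).
\end{equation}

\begin{Lemma}[separation of scales]\label{lem:sep}
For $h,h',k\in\cS$, one has $\Omega_{h+\Theta_\lambda h'}(k)\to\Omega_h(k)$ when $\lambda\to0$ and when $\lambda\to\infty$.
\end{Lemma}

\proof Expand $A[h+\Theta_\lambda h']$ and $\partial_kA[h+\Theta_\lambda h']$ by multilinearity, and consider a term which contains $\Theta_\lambda h'$. It has one factor $\partial_t$ and at most $N-1$ factors $\partial_y$. By (\ref{eq:decay}), a factor coming from $\Theta_\lambda h'$ is $O(\lambda^{\theta-1}(1+(|t|+z)/\lambda)^{-j})$, and its integral in $z$ is $O(\lambda^\theta(1+|t|/\lambda)^{-j})$, for every $j$.

Let $\lambda\to0$. Bound the factor $\partial_t$ by its supremum in $z$ and integrate the other factors. The term is $O(\lambda^{\theta-1}(1+|t|/\lambda)^{-j})$. So it tends to $0$ in $L^1((1+|t|)^idt)$ for every $i$.

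Let $\lambda\to\infty$. If the factor $\partial_t$ comes from $\Theta_\lambda h'$, the same method gives $O(\lambda^{N\theta-1})$. Otherwise this factor decreases rapidly in $z_2$, which dominates all the $z_i$, and the term is $O(\lambda^{\theta-1})$. In both cases the term is $O(\lambda^{-1/2})$. It has an extra factor $(1+|t|)^{-j}$ as soon as it contains $h$ or $k$.

In either limit, $Z_t[h+\Theta_\lambda h']$ converges to $Z_t[h]$ locally uniformly and is $O((1+t)^M)$ uniformly in $\lambda$. Moreover $\partial_kA[h+\Theta_\lambda h']\to\partial_kA[h]$ in $L^1((1+t)^idt)$ for every $i$. The lemma follows from (\ref{eq:Omega}). \eop

\begin{Lemma}\label{lem:onto}
There is $h\in\cS$ such that $\Omega_h:\cS\to\fn$ is onto.
\end{Lemma}

\proof Let $R_h=\Omega_h(\cS)$ and $s=\max_h\dim R_h$.

\underline{First step: $R_0$ generates $\fn$.} We have
\[
\Omega_0(k)=\sum_{j<M}\frac1{j!}\,\ad_{e_0}^j\int_0^\infty t^j\,\partial_tk(t)\,dt.
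\]
The moments appearing here are linearly independent functionals on $\cS$. Indeed, if $P(t)\mathbf 1_{t>0}$, with $P$ a polynomial, annihilates all the $\partial_tk$, then its Fourier transform is supported at $0$. It is then a polynomial on $\R$, so $P=0$. Hence $R_0$ contains every $\ad_{e_0}^je_i$, $i\ge1$. The Lie algebra generated by these elements is stable under $\ad_{e_0}$ and contains $e_1,\ldots,e_d$, so it is $\fn$. In particular $s\ge1$.

\underline{Second step: all the $R_h$ of dimension $s$ coincide.} For $\kk=(k_1,\ldots,k_s)$, put
\[
\Pi_h(\kk)=\Omega_h(k_1)\wedge\cdots\wedge\Omega_h(k_s).
\]
The maps $\Lambda_\lambda$ act diagonally on $\bigwedge^s\fn$, with eigenvalues of the form $\lambda^c$. Let $c$ be the smallest exponent such that some $\Pi_{h'}(\kk')$ has a nonzero component $\pi$ in the corresponding eigenspace. Fix these $h'$ and $\kk'$.

Take any $h,\kk$ with $\Pi_h(\kk)\neq0$, and let $h_\lambda=h+\Theta_\lambda h'$. When $\lambda\to0$, Lemma \ref{lem:sep} and (\ref{eq:cov}) give
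\[
\Pi_{h_\lambda}(\kk)\to\Pi_h(\kk),\qquad\lambda^{-c}\,\Pi_{h_\lambda}(\Theta_\lambda\kk')=\lambda^{-c}\Lambda_\lambda\Pi_{h'+\Theta_{1/\lambda}h}(\kk')\to\pi.
\]
For the second limit we used that the components with exponent below $c$ vanish identically. The two left sides are collinear, because $\dim R_{h_\lambda}\le s$. So $\Pi_h(\kk)$ is a multiple of $\pi$. Hence $R_h$ is a fixed space $R$ whenever $\dim R_h=s$.

On a line of $\cS$ through such an $h$, the rank is $s$ at all but finitely many points, since $\Pi$ is polynomial. By continuity, $R_h\subset R$ for every $h\in\cS$.

\underline{Third step.} The first expression in (\ref{eq:Omega}) gives the Maurer--Cartan equation
\[
[\Omega_h(k'),\Omega_h(k)]=\partial_{k'}\Omega_h(k)-\partial_k\Omega_h(k').
\]
The right side lies in $R$. Choosing $h$ with $R_h=R$, we see that $R$ is a Lie algebra. It contains $R_0$, so $R=\fn$. \eop

For a $D$-tuple $\kk$, let $\Delta_h(\kk)=\det(\Omega_h(k_1),\ldots,\Omega_h(k_D))$. This is a homogeneous polynomial in $h$ of degree $\nu=\sum_\beta(n(\beta)-1)$.

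\begin{Lemma}\label{lem:blocks}
For every $K$ and $\delta>0$, there are $h_1,\ldots,h_K\in\cS$ and $D$-tuples $\kk_1,\ldots,\kk_K$ in $\cS$ such that, for each $j$, the coefficients of $x\mapsto\Delta_{x_1h_1+\cdots+x_Kh_K}(\kk_j)$ differ from those of $x_j^\nu$ by less than $\delta$.
\end{Lemma}

\proof By Lemma \ref{lem:onto} we may choose $h_1,\kk_1$ with $\Delta_{h_1}(\kk_1)=1$. This settles the case $K=1$. Given a solution for $K-1$, take $h_K=\Theta_\lambda h_1$. Take $\kk_K=\Theta_\lambda\kk_1$, with its first entry divided by the determinant of $\Lambda_\lambda$ on $\fn$. When $\lambda\to0$, Lemma \ref{lem:sep} and (\ref{eq:cov}) show that the first $K-1$ polynomials converge pointwise to the previous ones, and that the last one converges to $\Delta_{x_Kh_1}(\kk_1)=x_K^\nu$. The degrees are bounded, so the coefficients converge. \eop

\subsection{Decay of the characteristic function}

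We now prove the last part of Theorem \ref{th:main}. Choose $r_0\ge1$ such that the $V_\beta(Y_0)$, for brackets $\beta\in\fn$ of length at most $r_0$, span $\R^m$. For large $\xi\in\R^m$, define $\eps$ by $|\xi|=\eps^{-2r_0}$. It suffices to prove that, for every integer $p\ge1$,
\begin{equation}\label{eq:goal}
|\E\,e^{\II\xi\cdot Y_T}|\lesssim\eps^p.
\end{equation}

\underline{Choice of parameters.} Take $M=(N+1)(2r_0+p+1)$. For a small $\kappa>0$, put
\[
L=\eps^{-\kappa},\qquad\sigma=\eps L,
\]
and choose $\gamma\ge\alpha-\kappa$. This is allowed, since neither $\cR$ nor $Y$ depends on $\gamma$. Let $K,\delta$ be given by Lemma \ref{lem:weyl} for the degree $\nu$ and the exponent $\lceil p/\kappa\rceil$. Let $h_j,\kk_j$ be given by Lemma \ref{lem:blocks}, and let $E\subset\cS$ be the space that they span, with the norm $|\cdot|$ of $\cH$.

Below, the exponents $C$ in the expressions $L^C$ depend only on $p,r_0,N,d$, and not on $\kappa$, $\gamma$ or $E$. We take $\kappa$ so small that $C\kappa<1/(N+1)$ for each of them. Then $L^C\eps^\gamma\to0$. Multiplicative constants may depend on everything except $\xi$ and the noise.

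\medskip
\underline{First step: separating the noise.} The map $g\mapsto g^\eps=\eps^\alpha g(\cdot/\eps)$ is an isometry of $\cH$. So we may write
\[
B=B'+g^\eps,
\]
where $g$ is a standard Gaussian vector in $E$, independent of $B'$. By (\ref{eq:decay}), for every $j$,
\begin{equation}\label{eq:geps}
y^{-\gamma}|f[g^\eps](t,y)|\lesssim|g|\,\big(1+(|t|+y)/\eps\big)^{-j}.
\end{equation}
Hence $[B']_{[0,T]}\lesssim[B]_{[0,T]}+|g|$. Also $F(B')\lesssim F(B)+|g|$ by Lemma \ref{lem:F}. It follows that $[B']_{[0,T]}$ and $\exp\cN_{[0,T]}(\cR B')$ have moments of all orders, uniformly in $\eps$.

Let $\Psi=\Phi_{\sigma T}[\cR B']$. This flow does not depend on $g$. By (\ref{eq:geps}), $[g^\eps]_{[\sigma,T]}=|g|\,O(\eps^\infty)$. So (\ref{eq:Rlip}) and (\ref{eq:lip}) give
\begin{equation}\label{eq:red1}
\E\,|Y_T-\Psi(Y_\sigma)|=O(\eps^\infty).
\end{equation}
Let $G$ be the event that $[B']_{[0,T]}$, $\|(D\Psi)^{-1}\|_\infty$ and $\|D^j\Psi\|_\infty$, $1\le j\le p+2$, are all at most $L$. It depends only on $B'$. By (\ref{eq:jac}) and Markov's inequality, $\P(G^c)=O(\eps^\infty)$. From now on we fix $B'$ in $G$ and regard $g$ as a variable.

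\medskip
\underline{Second step: reduction to a polynomial.} On $[0,\sigma]$, let $\hat X(g)$ be the rough path given by Lemma \ref{lem:est} for
\[
x=B'+g^\eps,\qquad\bar f=\tau f[B']+f[g^\eps].
\]
Here the truncation is frozen at $g=0$. Let $Z(g)$ be the signature of $\hat X(g)$ over $[0,\sigma]$.

Suppose $|g|\le L$. Then (\ref{eq:H1}) holds with $\theta=\gamma$ and a constant $O(L^{N+1})$, so $\|\hat X(g)\|\lesssim L^C$. Compare $\bar f$ with $\tau f[x]$. For $y\le\sigma$ they are equal, since both $|f[B']|$ and $|f[x]|$ are $O(L\sigma^\gamma)$ and hence less than $1$. For $y>\sigma$ they differ by at most $2|f[g^\eps]|=O(\eps^\infty)$. So (\ref{eq:H2}) holds with a constant function $e=O(\eps^\infty)$, and $\rho_{[0,\sigma]}(\cR x,\hat X(g))=O(\eps^\infty)$. Both rough paths have $\cN_{[0,\sigma]}=1$ for small $\eps$. By (\ref{eq:lip}), (\ref{eq:euler}) and the choice of $M$,
\[
|Y_\sigma-\cP(Z(g))|\lesssim L^C\eps^{2r_0+p+1}.
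\]
Therefore, for $|g|\le L$,
\begin{equation}\label{eq:red2}
|\xi\cdot\Psi(Y_\sigma)-\phi(g)|\lesssim\eps^p,\qquad\text{where }\phi(g)=\xi\cdot\Psi\big(\cP(Z(g))\big).
\end{equation}

The fields $f[x]$ and $\bar f$ are affine in $g$, and $a_n$ is $n$-linear in $\bar f$. So for each $y>0$, the component along a word $w$ of the signature of $X^y$ is a polynomial in $g$ of degree at most $n(w)$. Its part of degree $n(w)$ is obtained by replacing $B'$ with $0$. Both facts pass to the limit $y\to0$, so they hold for $Z(g)$.

Put $\tilde Z=\Lambda_{\eps,\eps^\alpha}^{-1}Z$. By (\ref{eq:ext}) and $\eps^{\gamma-\alpha}\le L$, we have on the ball $|g|\le L$
\begin{equation}\label{eq:Zbound}
|Z-1|\lesssim L^C\eps^\gamma,\qquad|\tilde Z|\lesssim L^C.
\end{equation}
These are polynomials of degree at most $M$, so all the derivatives of $Z$ and $\tilde Z$ are $O(L^C)$ on this ball.

\medskip
\underline{Third step: non-degeneracy.} For $k\in E$, let $\tilde\Omega_g(k)=(\partial_k\tilde Z)\tilde Z^{-1}$. This lies in $\fn$, because the coefficient of $e_0$ in $\tilde Z$ is constant. Its component along $\beta$ has degree at most $n(\beta)-1$ in $g$, and the part of that degree is again obtained by replacing $B'$ with $0$.

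After rescaling $t$ and $z$ by $\eps$, these leading parts are given by (\ref{eq:Omega}) with $h=g$, except that $t$ is restricted to $[0,L]$, and $z_2$ to $[0,1/\eps]$ in (\ref{eq:Ah}). They do not depend on $B'$. By (\ref{eq:decay}) they converge to $\Omega_g(k)$ as $\eps\to0$.

Let $P_j(g)$ be the determinant of the images of the $D$-tuple $\kk_j$ under $\tilde\Omega_g$. It has degree at most $\nu$, and its part of degree $\nu$ converges to $\Delta_g(\kk_j)$. Write $x\cdot h=\sum x_ih_i$. For small $\eps$, whatever $B'$ and $g\in E$, the polynomials $x\mapsto P_j(g+x\cdot h)$ satisfy the hypothesis of Lemma \ref{lem:weyl}.

Let $U=\{g:\max_j|P_j(g)|\le1/L\}$, and let $\mu$ be the standard Gaussian density on $E$. By translation invariance of Lebesgue measure,
\begin{equation}\label{eq:small}
\int_U\mu=\int_E\int_{[0,1]^K}(\mathbf 1_U\mu)(g+x\cdot h)\,dx\,dg\lesssim L^{-p/\kappa}\int_E\sup_{x\in[0,1]^K}\mu(g+x\cdot h)\,dg\lesssim\eps^p.
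\end{equation}

\underline{Fourth step: integration by parts.} Let $\zeta$ be smooth with values in $[0,1]$, equal to $1$ on $[0,1/4]$ and to $0$ on $[1,\infty)$. Put
\[
\chi(g)=\zeta(|g|^2/L^2)\,\Big(1-\zeta\big(L^2\textstyle\sum_jP_j(g)^2\big)\Big).
\]
By (\ref{eq:small}), $\int(1-\chi)\mu\lesssim\eps^p$. In view of (\ref{eq:red1}) and (\ref{eq:red2}), it remains to show that $|\int e^{\II\phi}\chi\mu|\lesssim\eps^p$, uniformly over $B'$ in $G$.

Let $\xi_0=\xi/|\xi|$. Since $\|(D\Psi)^{-1}\|_\infty\le L$, H\"ormander's condition provides a basis element $\beta$ of length at most $r_0$ such that
\[
|\xi_0\cdot D\Psi(Y_0)V_\beta(Y_0)|\ge c/L.
\]
By Cramer's rule, there are polynomial vector fields $W_j$ on $E$, with values in the span of $\kk_j$, such that $\tilde\Omega_g(W_j(g))=P_j(g)\beta$. On the support of $\chi$, put
\[
W=\frac{\sum_jP_jW_j}{\sum_jP_j^2}.
\]
Then $\partial_W\tilde Z=\beta\tilde Z$. Hence $\partial_WZ=\eps^{\alpha n(\beta)+n_0(\beta)}\beta Z$, and
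\[
\partial_W\phi=\lambda\,b(g),\qquad\lambda=|\xi|\,\eps^{\alpha n(\beta)+n_0(\beta)}\ge\eps^{-1},\qquad b=\xi_0\cdot D\Psi(\cP(Z))\,\cP(\beta Z).
\]
At $Z=1$, the expression $b$ equals $\xi_0\cdot D\Psi(Y_0)V_\beta(Y_0)$. By (\ref{eq:Zbound}) it differs from this value by $O(L^C\eps^\gamma)$, so $|b|\ge c/(2L)$ for small $\eps$.

On the support of $\chi$ we also have $\sum P_j^2\ge1/(4L^2)$ and $|g|\le L$. So $W/b$, $\chi$ and their derivatives up to order $p+1$ are $O(L^C)$ there, and the derivatives of $\mu$ up to that order are $O(L^C\mu)$. Since $e^{\II\phi}=(\II\lambda b)^{-1}\partial_We^{\II\phi}$, integrating by parts $p+1$ times gives
\[
\Big|\int e^{\II\phi}\chi\mu\Big|\lesssim\lambda^{-p-1}L^C\le\eps^p.
\]
This proves (\ref{eq:goal}) and completes the proof of Theorem \ref{th:main}. \eop

\section{Optimality and final remarks}\label{s:end}

\subsection{Proof of Theorem \ref{th:opt}}

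Write $\cN=\cN_{[0,1]}(X)$. On an interval where $\omega_X\le1$, every $|X^n_{st}|$ is at most $1$. Fix a smooth, compactly supported function $\zeta$ equal to $1$ on $[0,1]$. We use that $\|\zeta P\|_{H^{\alpha+1/2}(\R)}$ is bounded by a constant times the periodic Sobolev norm of $P$, for $P$ periodic with a given period.

\medskip
{\bf 1.} Let $h_n(t)=\zeta(t)\cos(\pi nt)\,e_1$, so that $\|h_n\|_\cH^2\lesssim n^{1+2\alpha}$. If the oscillation of $B-h_n$ on $[0,1]$ is less than $1$, then $B$ has an increment larger than $1$ on each of the $n$ intervals $[i/n,(i+1)/n]$. Each of them must contain a point of the partition in its interior, so $\cN>n$. The event that $B$ has oscillation less than $1$ on $[0,1]$ is symmetric and has positive probability. The second inequality in (\ref{eq:CM}) gives the result.

\medskip
{\bf 2.} Let $\cA=X^2_{01}(1,2)$, viewed as a function of $B$. For $h\in C_c^\infty(\R;\R^d)$, put $I(h)=\int_0^1(h_t(1)-h_0(1))\,dh_t(2)$. Since $\cA$ lies in a finite sum of chaoses,
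\[
P_h(R)=\cA(B+Rh)-R^2I(h)
\]
is a polynomial in $R$ with random coefficients.

\underline{First step: for some $h$, the degree of $P_h$ is at least $2$ with positive probability.} This rests on the Hilbert--Schmidt obstruction that also underlies \cite{CQ,ChF,Han}. If the claim fails, the second Malliavin derivative satisfies $D^2\cA(h,h)=2I(h)$ a.s.\ for every $h$. Consider
\[
g_j=j^{-\frac12-\alpha}\,\zeta(t)\cos(2\pi jt)\,e_1,\qquad g_j'=j^{-\frac12-\alpha}\,\zeta(t)\sin(2\pi jt)\,e_2,\qquad j\ge1.
\]
Each of these two sequences is the image of the canonical basis of $\ell^2$ under a bounded operator into $\cH$. The form $\E D^2\cA$ is Hilbert--Schmidt, so $\sum_j|\E D^2\cA(g_j,g_j')|^2<\infty$. But polarization gives $\E D^2\cA(g_j,g_j')=I(g_j+g_j')=\pi j^{-2\alpha}$. This is a contradiction when $\alpha\le1/4$. Fix $h$ as in the claim.

\underline{Second step: a pathwise bound.} For an integer $R\ge1$, let $t_i=i/R$. By multiplicativity,
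\begin{equation}\label{eq:SR}
S_R:=\sum_{i<R}X^2_{t_it_{i+1}}(1,2)=\cA-\sum_{i<R}X^1_{0t_i}(1)\,X^1_{t_it_{i+1}}(2).
\end{equation}
Let $O_R$ be the largest oscillation of the path on one of the intervals $[t_i,t_{i+1}]$. Refine this grid by a partition which realizes $\cN$. There are at most $\cN+R$ pieces, and on each of them $|X^1|\le1$ and $|X^2|\le1$. Applying multiplicativity inside each $[t_i,t_{i+1}]$ gives
\begin{equation}\label{eq:SN}
|S_R|\le(\cN+R)(1+O_R).
\end{equation}

\underline{Third step.} Evaluate these quantities at the path $B+Rh$. This is legitimate, since its law is equivalent to that of $B$. Let $\|B\|_\infty$ be the supremum over $[0,1]$. Expand the last sum in (\ref{eq:SR}), and sum by parts in the term where increments of $B$ multiply values of $h$. One finds $R^2I(h)+O(R(1+\|B\|_\infty)^2)$. Hence
\[
S_R(B+Rh)=P_h(R)+O\big(R(1+\|B\|_\infty)^2\big),\qquad O_R(B+Rh)\lesssim1+\|B\|_\infty.
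\]
By the first step, there is an event of positive probability on which $\|B\|_\infty\le C$ and $|P_h(R)|\ge cR^2$ for all $R\ge R_0$, with deterministic $c$, $C$ and $R_0$. On this event, (\ref{eq:SN}) gives $\cN(B+Rh)\ge c'R^2$ for large $R$. The first inequality in (\ref{eq:CM}) then yields
\[
\P(\cN\ge c'R^2)\ge c''e^{-R^2\|h\|_\cH^2}
\]
for all large integers $R$. This is the desired bound. \eop

\subsection{Remarks on the construction}\label{ss:remarks}

{\it Approximation by ordinary equations.} By Lemma \ref{lem:est} and the continuity of the solution map, $Y$ is the almost sure limit, as $y\to0$, of the solutions of $\dot Y=V_0(Y)+V_{A(t,y)}(Y)$. These are the equations driven by the smoothed noise, corrected by the explicit and adapted bracket drifts (\ref{eq:an}).

\medskip\noindent
{\it The untruncated version.} Taking $\bar f=f$ in Definition \ref{def:reg} gives a rough path whose $n$-th level lives in the chaoses of order at most $n$, as in \cite{Unt10}. It has the same symmetries, memory, H\"older estimate and rate of convergence as $\cR B$. By Theorem \ref{th:opt}, it violates the tail estimate when $\alpha\le1/4$ and $d\ge2$.

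\medskip\noindent
{\it Memory.} For $d=2$ and $\alpha\le1/4$, the length $\ell$ in Theorem \ref{th:main} cannot be taken to be $0$, by \cite{ChF,Han}.

\medskip\noindent
{\it What is not proved.} The truncation and the finite memory both break scale invariance. Accordingly, we obtain the moment estimates only on bounded intervals, whereas \cite{Unt10,Xu} state H\"older estimates on the whole line. When $1/\alpha$ is an integer, our bound on the top level also has a logarithm, which is absent from \cite{Xu}; this has no effect on the H\"older exponents $\gamma<\alpha$. We do not know whether an exactly self-similar rough path over $B$ can satisfy the tail estimate for $\alpha\le1/4$ and $d\ge2$. By Theorem \ref{th:opt}, its L\'evy area would need infinitely many chaos components.

\end{document}
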